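# Counting integers with restricted digits in several bases

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yu proved that infinitely many integers omit the digit 0 in k given large, multiplicatively independent bases. We determine the exact exponent of their counting function, and lower the size of the bases needed for infinitude to 16k. The same method gives the conjectured exponent for the number of n with $\binom{2n}{n}$ coprime to $pq$, for all but finitely many pairs of odd primes. It also lowers the threshold in the Bloom–Croot theorem for three primes from $10^{94}$ to 67.

## 1. Results

Throughout, $k\ge2$. Bases $b_1,\dots,b_k\ge 2$ are *pairwise independent* if $\log b_i/\log b_j\notin\mathbb Q$ for $i\ne j$.

### Omitting a digit

Fix a digit $z_i$ in each base $b_i$. Let $A(N)$ count the integers $1\le n\le N$ whose base-$b_i$ expansion omits $z_i$ for every $i$. Put $M=\min b_i$.

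For $z_i=0$, Yu [Y1] proved that $A(N)\to\infty$ if the bases are multiplicatively independent and $M$ exceeds an unspecified function of $k$. The best later result I know is due to Yavicoli and Yu [YY]. They removed the independence hypothesis, treated other digits, and obtained a threshold of order $k\log k$, equal to $79\,904\,626$ for $k=3$. Both papers assert only infinitude.

**Theorem 1.**

(a) If $M\ge16k$, then $A(N)\gg N^{1-5.5k/(M\log M)}$. No independence is needed.

(b) If the bases are pairwise independent and $M\ge32k(k-1)$, then
$$A(N)=N^{s+o(1)},\qquad s=\sum_{i=1}^k\frac{\log(b_i-1)}{\log b_i}-(k-1).$$
If the numbers $1/\log b_i$ are linearly independent over $\mathbb Q$, then $M\ge32k$ suffices.

For $k=3$ this gives infinitude from $M=48$, and the exact exponent from $M=192$.

### Two primes

For distinct odd primes $p,q$, let $C_{p,q}(N)$ count the $n\le N$ with $\gcd\big(\binom{2n}n,pq\big)=1$. Erdős, Graham, Ruzsa and Straus [EGRS] proved that $C_{p,q}(N)\to\infty$, and Yu [Y1] proved that $C_{p,q}(N)\gg\log N$. The exponent below is predicted by Pomerance's heuristic [Po] and conjectured in [Y1].

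**Theorem 2.** For all but finitely many pairs $\{p,q\}$, and in particular whenever $p,q>400$,
$$C_{p,q}(N)=N^{s+o(1)},\qquad s=\frac{\log\frac{p+1}2}{\log p}+\frac{\log\frac{q+1}2}{\log q}-1.$$

Upper bounds with the exponents of Theorems 1(b) and 2 follow from work on Furstenberg's intersection conjecture [Sh, Wu, BY, CS]. The new content is the matching lower bounds. Our proofs give both.

### Almost all digits small

Improving on [CMS], Bloom and Croot [BC] found infinitely many $n$ with all but $\varepsilon\log n$ of their base-$b_i$ digits below $\kappa_ib_i$, for every $i$. They assume pairwise independence and $\sum_i\log_{b_i}(320k^5/\kappa_i)<1/(2k)$. With $\ell_i=\lceil\kappa_ib_i\rceil$, the conjectured sufficient condition is $\sum_i\log_{b_i}(b_i/\ell_i)<1$. We reach this up to a factor 2 inside the logarithm.

**Theorem 3.** Let the bases be pairwise independent, and let $1\le\ell_i\le b_i$ be integers with
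$$\alpha_0:=\sum_i\log_{b_i}(2b_i/\ell_i)<1.$$
For every $\varepsilon>0$ and all large $N$, at least $N^{1-\alpha_0}$ integers $0\le n<N$ have, for every $i$, all but at most $\varepsilon\log N$ of their base-$b_i$ digits below $\ell_i$.

In particular, for any three distinct primes $p_i\ge67$ and any $\varepsilon>0$, infinitely many $n$ satisfy $v_{p_i}\binom{2n}n\le\varepsilon\log n$ for $i=1,2,3$.

The last statement is proved in [BC] for $p_i\ge10^{94}$. Graham's problem on 105 is not settled here, and our proof of Theorem 2 does not cover small pairs such as $\{3,5\}$.

### Method

We impose the digit conditions one at a time, from the most significant digit down. A crude argument limits the measure lost at every step. Fourier analysis then shows that almost every step loses the expected proportion.

Several ingredients are borrowed:

- Fourier $\ell^1$ bounds for digit functions are standard; see [Ma]. Yu [Y2] averages them over directions.
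- Working on an orbit closure to avoid Schanuel's conjecture is in the spirit of [CMS, BC].
- Lemma 4 adapts the local lemma argument of Peres and Schlag [PS].
- Lemma 7 is a quantitative form of the gap argument of [EGRS, Y1].

## 2. Preliminaries

Implied constants may depend on the bases and on other fixed parameters. Write $e(t)=e^{2\pi it}$ and $\mathbf 1=(1,\dots,1)$, and write $\lambda\xi$ for the coordinatewise product. Let $\lceil t\rceil_i$ be the least power of $b_i$ that is at least $t$.

A *step* is a pair $u=(i,j)$ with $j\ge0$. It has index $i(u)=i$, base $b_u=b_i$, scale $c_u=b_i^j$, and digit $d_u(x)=\lfloor x/c_u\rfloor\bmod b_u$ for real $x$. Put
$$\lambda(u)=\big(c_u/\lceil c_u\rceil_i\big)_{i\le k}.$$
The base-$b_i$ digits of $x$ at scales at least $c_u$ are then the digits of $\lfloor\lambda_i(u)x/c_u\rfloor$.

### Digit functions

For $g:\{0,\dots,b-1\}\to\mathbb R$, put
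$$\hat g(t)=\frac1b\sum_dg(d)e(-dt),\qquad \|g\|=\sup_t\sum_{a=0}^{b-1}\Big|\hat g\Big(\frac{t+a}b\Big)\Big|.$$
If $g'$ is defined on $\{0,\dots,b'-1\}$, define $g\otimes g'$ on $\{0,\dots,bb'-1\}$ by $(g\otimes g')(d+bd')=g(d)g'(d')$.

**Lemma 1.**

1. $\max|g|\le\|g\|\le(\sum_d g(d)^2)^{1/2}$.
2. $\max|g|\cdot\|g'\|\le\|g\otimes g'\|\le\|g\|\,\|g'\|$.
3. If $g=(b/\ell)1_{[0,\ell)}$ with $1\le\ell\le b$ an integer, then $\|g\|\le2+(b/\ell)\log(b+1)$.

*Proof.* By Fourier inversion, the sum defining $\|g\|$ is at least $\max|g|$ for every $t$. Parseval's identity gives $\sum_a|\hat g((t+a)/b)|^2=b^{-1}\sum g(d)^2$, and Cauchy–Schwarz completes part 1.

For part 2, the transform of $g\otimes g'$ is $\hat g(t)\hat g'(bt)$. Write $a=a'+b'a''$ and sum over $a''$ first. The inner sum lies between $\max|g|$ and $\|g\|$.

For part 3, we have $|\hat g(t)|\le\min\big(1,(2\ell\operatorname{dist}(t,\mathbb Z))^{-1}\big)$. For each $j\ge0$, at most two of the points $(t+a)/b$ have distance from $\mathbb Z$ in $[j/b,(j+1)/b)$. Finally $\sum_{1\le j\le b/2}1/j\le\log(b+1)$. ∎

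A *digit function* on $\mathbb R^k$ is a product
$$f(y)=\prod_ig_i\big(\lfloor y_i\rfloor\bmod b_i^{a_i}\big),\qquad\text{with}\quad\|f\|:=\prod_i\|g_i\|.$$
It is periodic, with Fourier coefficients $\hat f(\xi)$ indexed by $\xi\in\prod_i b_i^{-a_i}\mathbb Z$. Call $f$ *balanced* if some $g_i$ equals $g\otimes g'$, where $g$ has mean zero on $\{0,\dots,b_i-1\}$.

**Lemma 2.** For $0<\varepsilon\le1$, we have $\sum_\xi|\hat f(\xi)|(1+|\xi|)^{-\varepsilon}\ll_\varepsilon\|f\|$. If $f$ is balanced, then $\hat f(0)=0$ and
$$\sum_{\xi\ne0}|\hat f(\xi)|\max(|\xi|^{-1},|\xi|^{-\varepsilon})\ll_\varepsilon\|f\|.$$

*Proof.* We have $\hat f(\xi)=\prod_i\hat g_i(\xi_i)\int_0^1e(-\xi_iy)\,dy$. Each integral is $O(1/(1+|\xi_i|))$, and the sum of $\prod_i|\hat g_i(\xi_i)|$ over a half-open unit cube is at most $\|f\|$. This proves the first bound, and the second in the range $|\xi|\ge1$.

For $|\xi|<1$, use $|\hat g_i(\xi_i)|\ll|\xi|\max|g|\cdot|\widehat{g'}(b_i\xi_i)|$ and the lower bound in Lemma 1(2). ∎

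### Averaging over steps

Put $\sigma_0=1$ if the numbers $1/\log b_i$ are linearly independent over $\mathbb Q$, and $\sigma_0=1/(k-1)$ otherwise.

**Lemma 3.** Let the bases be pairwise independent, and fix $i_0$. There are distinct reals $\gamma_1,\dots,\gamma_k$ and a finite measure $\rho$, compactly supported in $(0,\infty)^k$, with the following properties.

1. For every continuous $\Phi\ge0$ on $(0,\infty)^k$,
$$\sum_{i(u)=i_0,\ c_u\le N}\Phi(\lambda(u))\le\Big(\int\Phi\,d\rho+o(1)\Big)\log N.$$
2. The measure $\rho$ is a mixture of the measures $dh$ on arcs $\lambda(h)=(\lambda_ie^{\gamma_ih})_i$, $0\le h\le1$.
3. For $0<\sigma<\sigma_0$ and $\xi\ne0$, we have $\int|\lambda\cdot\xi|^{-\sigma}d\rho(\lambda)\ll_\sigma|\xi|^{-\sigma}$.

*Proof.* Let $\omega_i=-\log b_{i_0}/\log b_i$ and $\Lambda(\theta)=(b_i^{-\theta_i})_i$. For $u=(i_0,j)$ we have $\lambda(u)=\Lambda(\{j\omega\})$, with fractional parts taken coordinatewise.

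Let $\Gamma$ be the closure of $\mathbb Z^k+\mathbb Z\omega$. Its identity component $V$ is a rational subspace. For $i\ne i_0$ the number $\omega_i$ is irrational, so the $i$th coordinate does not vanish identically on $V$.

Hence, for any $i\ne i'$, some rational $w\in V$ has $(w_i,w_{i'})\ne(0,0)$. For this vector, $w_i\log b_i\ne w_{i'}\log b_{i'}$ by pairwise independence. We can therefore choose $w\in V$ with $|w|_\infty\le1$ such that the numbers $\gamma_i=-w_i\log b_i$ are all distinct.

Let $\mu$ be the Haar measure on $\Gamma$ giving $[0,1)^k$ mass 1. The points $j\omega$ equidistribute in $\Gamma/\mathbb Z^k$. So the upper limit of the averages of $\Phi(\Lambda(\{j\omega\}))$ is at most
$$\int_{[0,1]^k}\Phi(\Lambda(\theta))\,d\mu\le\int_{[-1,2]^k}\int_0^1\Phi(\Lambda(\theta+hw))\,dh\,d\mu(\theta),$$
where we used translation invariance. Define $\int\Phi\,d\rho$ as the right side divided by $\log b_{i_0}$. This gives parts 1 and 2.

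On an arc, put $F(h)=\lambda(h)\cdot\xi$. The Vandermonde matrix of the $\gamma_i$ is invertible, so $\max_{j<k}|F^{(j)}(h)|\gg|\xi|$. Also $|F^{(j)}|\ll|\xi|$ for $j\le k$. Thus $[0,1]$ splits into $O(1)$ intervals, on each of which $|F^{(j)}|\gg|\xi|$ for one $j<k$.

The standard sublevel estimate says that if $|F^{(j)}|\ge1$ on an interval, with $j\ge1$, then $|\{|F|\le t\}|\ll_jt^{1/j}$ there. Consequently
$$\rho\{\lambda:|\lambda\cdot\xi|\le t|\xi|\}\ll t^{1/(k-1)}.$$
If the $1/\log b_i$ are linearly independent, then $V=\{\theta_{i_0}=0\}$. In that case $\rho$ has bounded density on finitely many hyperplanes $\lambda_{i_0}=\text{const}>0$, and the bound improves to $O(t)$. Part 3 follows. ∎

We also use the following observation. Let $f$ be a digit function, and let $\nu$ be a finite signed measure such that $|\nu|$ gives no mass to any hyperplane $\{X_i=\text{const}\}$. By dominated convergence, $\int f(y-\lambda X)\,d\nu(X)$ is continuous in $(y,\lambda)$. It is periodic in $y$, so
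$$\sup_y\Big|\int f(y-\lambda X)\,d\nu(X)\Big|\le\sum_\xi|\hat f(\xi)|\,|\hat\nu(\lambda\xi)|,\tag{1}$$
and the left side is continuous in $\lambda$.

## 3. Proof of Theorem 1

Assume $M\ge16k$, and put $\tau=k/(M\log M)$ and $\delta=5.5\tau$. Then $M^\delta<\sqrt2$ and $1-5/M\ge e^{-5.5/M}$.

Let $I$ be any half-open interval of length $N$. Number the steps with $b_uc_u\le N$ as $u=1,2,\dots$, in order of nonincreasing scale. Let $\chi_u$ be the indicator of $\{d_u=z_{i(u)}\}$. This set consists of *holes* of length $c_u$, repeated with period $b_uc_u$.

Put $G_0=I$ and $G_u=G_{u-1}\cap\{\chi_u=0\}$. Let $G(T)$ be the set left after all steps of scale at least $T$, and let $n(T)$ be its number of components. Let $G_{\rm end}$ be the final set.

**Lemma 4.** For every $u$ we have $|G_u|\ge(1-5/M)|G_{u-1}|$. Moreover, for $c_u<T\le N$,
$$|G(T)|\le Q,\qquad T\,n(T)\le\tfrac43Q,\qquad\text{where }Q=(MT/c_u)^\delta|G_{u-1}|.\tag{2}$$

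*Proof.* Let $h_u$ be the number of holes of step $u$ that meet $G_{u-1}$. We prove by induction that $h_uc_u\le(5/M)|G_{u-1}|$.

Suppose this holds for all steps before $u$, and let $v\le u$. At most $k(1+\log(c_v/c_u)/\log M)$ steps have scale in $[c_u,c_v]$. Hence
$$|G_{v-1}|\le(Mc_v/c_u)^\delta|G_{u-1}|.$$
This gives $|G(T)|\le Q$. It also gives $T=(T/N)|G_0|\le (T/N)^{1-\delta}Q\le Q$.

Removing a hole adds at most one component, so
$$T\,n(T)\le T+T\sum_{c_v\ge T}h_v\le Q+\frac{5Q}M\sum_{c_v\ge T}\Big(\frac T{c_v}\Big)^{1-\delta}\le Q+\frac{5kQ/M}{1-M^{\delta-1}}\le\frac43Q.$$
This proves (2).

Now take $T=b_uc_u$. An interval of length $L$ meets at most $L/T+1+1/b_u\le L/T+33/32$ holes of step $u$. Since $G_{u-1}\subset G(T)$, we get $h_uT\le(1+\frac{33}{32}\cdot\frac43)Q=\frac{19}8Q$. Therefore
$$h_uc_u\le\tfrac{19}8M^\delta b_u^{\delta-1}|G_{u-1}|\le\tfrac{19}8M^{2\delta-1}|G_{u-1}|\le\tfrac5M|G_{u-1}|.\qquad∎$$

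There are at most $k\log N/\log M$ steps, so
$$|G_{\rm end}|\ge N^{1-\delta}.\tag{3}$$

### The exact exponent in an interval

Suppose now that the bases are pairwise independent and $M\ge32k/\sigma_0$. We claim that, uniformly in $I$,
$$|G_{\rm end}|=N^{s+o(1)}.\tag{4}$$

Fix a large $D$. Implied constants will not depend on $D$. Consider a step $u$ in base $b_{i_0}$, with scale $c$. After discarding $O_D(1)$ steps, we may assume that $c>1$ and $ce^{2D}\max b_i\le N$.

Let $\mathcal L$ be the set of steps with scale in $(c,ce^D)$. It has at most $r:=M\tau D+k$ members. For $S\subset\mathcal L$, put $\chi_S=\prod_{v\in S}\chi_v$. With $m=\lceil10\tau D\rceil$, the Bonferroni inequalities give
$$\Big|\prod_{v\in\mathcal L}(1-\chi_v)-\sum_{|S|<m}(-1)^{|S|}\chi_S\Big|\le\sum_{|S|=m}\chi_S.$$
Put $f_S=(\chi_u-1/b_u)\chi_S$. Since $G(ce^D)\subset G(ce^{2D})$,
$$\Big|\int_{G_{u-1}}\Big(\chi_u-\frac1{b_u}\Big)\Big|\le\sum_{|S|<m}\Big|\int_{G(ce^D)}f_S\Big|+\sum_{|S|=m}\int_{G(ce^{2D})}\chi_S.\tag{5}$$

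Regard $\chi_S$ and $f_S$ as digit functions evaluated at $y=x\lambda(u)/c$. The functions $f_S$ are balanced. The number $a_i$ of base-$b_i$ digits involved is within 1 of $D/\log b_i$. The family of these functions depends on $u$ only through $i_0$ and $a=(a_i)$, and $a$ has $O(1)$ possible values.

For a digit function $f$, define
$$\Delta_Y(f,\lambda)=\sup_{y,\ 0\le L\le Y}\frac1Y\Big|\int_0^L\big(f(y+x\lambda)-\hat f(0)\big)dx\Big|.$$
As in (1), this is continuous in $\lambda$, and it is at most $\sum_{\xi\ne0}|\hat f(\xi)|(Y|\lambda\cdot\xi|)^{-\sigma}$ for $0<\sigma<\sigma_0$. The nonzero frequencies of $\chi_S$ satisfy $|\xi|\gg e^{-D}$. Lemmas 2 and 3 therefore give
$$\int\Delta_{e^D}(f_S,\lambda)\,d\rho\ll e^{-\sigma D}\|f_S\|,\qquad\int\Delta_{e^{2D}}(\chi_S,\lambda)\,d\rho\ll e^{-\sigma D}\|\chi_S\|.\tag{6}$$

By (2), the set $G(T)$ can be cut into $O\big(T^{-1}(T/c)^\delta|G_{u-1}|\big)$ intervals of length at most $T$. So (5) yields
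$$\Big|\frac{|G_u|}{|G_{u-1}|}-\Big(1-\frac1{b_u}\Big)\Big|\ll\Phi_D(\lambda(u)),\tag{7}$$
where
$$\Phi_D(\lambda)=e^{11\tau D}\sum_a\Big[\sum_{|S|<m}\Delta_{e^D}(f_S,\lambda)+\sum_{|S|=m}\big(\hat\chi_S(0)+\Delta_{e^{2D}}(\chi_S,\lambda)\big)\Big].$$

We now bound $\int\Phi_D\,d\rho$. Put $\varepsilon=\sigma_0/(4k)\le1/8$. By Lemma 1, the indicator of one digit has norm 1. The constant function 1 on a run of $l$ base-$b$ digits has norm at most
$$3+l\log b\le\varepsilon^{-1}b^{\varepsilon l}.$$
The digits outside $S$ form at most $|S|+k$ runs. Hence, for $|S|\le m$,
$$\|f_S\|,\ \|\chi_S\|\ll\varepsilon^{-m}e^{\sigma_0D/4}.$$
The number of sets $S$ with $|S|\le m$ is at most $(er/m)^m\ll(eM/10)^{10\tau D}$. Also $e/(10\varepsilon)\le M$, and $\hat\chi_S(0)\le M^{-m}$ when $|S|=m$. Combining these bounds with (6),
$$\int\Phi_D\,d\rho\ll\exp\Big(\Big(11\tau+\frac{\sigma_0}4+\frac{20k}M-\sigma\Big)D\Big)+e^{11\tau D}(e/10)^{10\tau D}.$$
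The second term is at most $e^{-2\tau D}$. For the first, $k/M\le\sigma_0/32$ and $\log M>4$ give
$$11\tau+\frac{\sigma_0}4+\frac{20k}M\le\Big(\frac{11}{128}+\frac14+\frac58\Big)\sigma_0<\sigma_0.$$
Taking $\sigma$ close to $\sigma_0$, we conclude that $\int\Phi_D\,d\rho\to0$ as $D\to\infty$.

By Lemma 3(1), applied for each $i_0$, the left side of (7) therefore sums to $o(\log N)$ over all steps. All the ratios lie in $[1/2,1]$ by Lemma 4. Thus
$$\log\frac{|G_{\rm end}|}N=\sum_u\log(1-1/b_u)+o(\log N)=(s-1+o(1))\log N.$$
This is (4).

### Passing to integers

For the upper bound in (b), apply (4) to the intervals $I=[2^j,2^{j+1})$. If $n\in I$ is counted by $A$, then $[n,n+1)\subset G_{\rm end}$. Now sum over $j$.

For the lower bounds, we use that the return times of a linear flow on a torus to a neighbourhood of 0 have bounded gaps. So for every large $N$ there are $X\asymp N$, with $X\le N$, and integers $m_i$ such that $X\le b_i^{m_i}\le2X$ for all $i$.

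Remove from $[0,X)$ the points whose digit at scale $b_i^{m_i-1}$ is $z_i$ for some $i$. This removes at most $k$ intervals, of total length at most $2kX/M\le X/8$. What remains contains an interval $I$ of length $X/(2k)$.

Since $b_i^{m_i-1}\le|I|<b_i^{m_i}$, the steps for $I$ are exactly the remaining digit positions. So $\lfloor x\rfloor$ omits the prescribed digits for every $x\in G_{\rm end}$, and $A(N)\ge|G_{\rm end}|-1$. Now (3) gives (a), and (4) gives (b). ∎

## 4. A one-step estimate for weighted digits

From now on the bases are pairwise independent. For each $i$, fix a finite family $\Psi_i$ of nonnegative functions on $\{0,\dots,b_i-1\}$ with mean 1. Put
$$\alpha=\sum_i\log_{b_i}\Big(\sum_{\psi\in\Psi_i}\|\psi\|\Big).$$
Fix $\beta>0$, and assume that $\alpha+\beta<1$.

Let $I=[0,N)$. Number the steps with $c_u<N$ in order of nonincreasing scale, and choose a weight $\psi_u\in\Psi_{i(u)}$ for each. Define
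$$Z_u=\int_I\prod_{v\le u}\psi_v(d_v(x))\,dx,\qquad Z_0=N.$$
For $1\le t\le N$, $X\in\mathbb R^k$ and $x\in\mathbb R$, define
$$W_t(X)=1_I(X_1)\prod_{c_v\ge t}\psi_v(d_v(X_{i(v)})),$$
$$W_t^*(x)=\sup_{|X-x\mathbf 1|_\infty\le t}W_t(X),\qquad Z^*(t)=\int_{\mathbb R}W_t^*.$$
By Lemma 1(1), we have $W_t\ll(t'/t)^\alpha W_{t'}$ for $t\le t'$.

**Proposition 5.** Let $\eta>0$. For all large $N$ there is a set of at most $\eta\log N$ *exceptional* steps, independent of the choice of weights, such that every other step satisfies
$$|Z_u-Z_{u-1}|\le\eta\,\Omega_u,\qquad\text{where }\Omega_u=\sup_{2c_u\le t\le N}(t/c_u)^{-\beta}Z^*(t).$$

A direct use of Lemma 3(3) would require $\alpha+\beta<1/(k-1)$. We avoid this loss by averaging at $k$ different scales, one for each order of vanishing of $\lambda(h)\cdot\xi$.

*Proof.* We treat the steps in one base $b_{i_0}$. Take $\gamma_i$ and $\rho$ from Lemma 3, and put $\mathbf v_j=(\gamma_i^j)_i$ for $0\le j<k$. These vectors form a basis of $\mathbb R^k$, and $\mathbf v_0=\mathbf 1$. Choose $0<\varepsilon<1$ with $(1-\varepsilon)^2>\alpha+\beta$. For large $R$, put $R_l=R^{\varepsilon^{k-l}}$ for $1\le l\le k$, so that $R_{l-1}=R_l^\varepsilon$.

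*The averaging measures.* Let $Y_0,\dots,Y_{k-1}$ be independent random variables with density $(1-|y|)_+$. Its Fourier transform is $\phi(t)=(\sin\pi t/\pi t)^2$. Fix $\kappa>0$ with $\kappa\sum_j|\mathbf v_j|_\infty\le1/(2k)$. Let $\mu_l$ be the law of
$$\kappa R_l\sum_{j=0}^{k-l}Y_j\mathbf v_j.$$
Writing $\delta_0$ for the point mass at 0, put
$$\nu_l=\mu_l*(\delta_0-\mu_{l-1})*\dots*(\delta_0-\mu_1).$$
Then $\nu_l$ is supported in $\{|X|_\infty\le R_l/2\}$, and (1) applies to it. Also
$$\delta_0=\nu_1+\dots+\nu_k+(\delta_0-\mu_k)*\dots*(\delta_0-\mu_1).\tag{8}$$

*The multipliers.* Put $m_l(\xi)=\int|\hat\nu_l(\lambda\xi)|\,d\rho$. On an arc of Lemma 3, let $F(h)=\lambda(h)\cdot\xi$. Then $F^{(j)}(h)=\mathbf v_j\cdot(\lambda(h)\xi)$, so
$$\hat\mu_l(\lambda(h)\xi)=\prod_{j\le k-l}\phi(\kappa R_lF^{(j)}(h)).$$
For $l=1$, this gives $m_1(\xi)\ll(R_1|\xi|)^{-1}$.

For $l\ge2$, we have $|1-\hat\mu_{l-1}(\lambda(h)\xi)|\ll R_{l-1}\sum_{j\le k-l+1}|F^{(j)}(h)|$. Hence
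$$|\hat\nu_l(\lambda(h)\xi)|\ll R_{l-1}\Big(\phi(\kappa R_lF)\,|F|+\sum_{j=1}^{k-l+1}\phi(\kappa R_lF^{(j-1)})\,|F^{(j)}|\Big).$$
The first term in the bracket is $O(1/R_l)$ pointwise. Each $F^{(j)}$ is a real exponential sum with $k$ terms, so it vanishes identically or has fewer than $k$ zeros. Changing variables on the intervals where $F^{(j-1)}$ is monotone, each other term has integral $O(1/R_l)$. Thus $m_l(\xi)\ll R_{l-1}/R_l$.

For every $l$ we now have $m_l(\xi)\ll R_l^{\varepsilon-1}\max(1,|\xi|^{-1})$. The factor $j=0$ of $\hat\mu_l$ and Lemma 3(3) also give $m_l(\xi)\ll|\xi|^{-1/k}$. Taking a weighted geometric mean when $|\xi|\ge1$, we obtain
$$m_l(\xi)\ll R_l^{-(1-\varepsilon)^2}\max(|\xi|^{-1},|\xi|^{-\varepsilon/k}).\tag{9}$$

*Localization.* Let $u$ be a step in base $b_{i_0}$ whose scale $c$ satisfies $1<c\le N/R$. Put
$$G(X)=1_I(X_1)\,\big(\psi_u(d_u(X_{i_0}))-1\big)\prod_{v<u}\psi_v(d_v(X_{i(v)})),$$
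so that $Z_u-Z_{u-1}=\int G(x\mathbf 1)\,dx$. Convolve $G$ with (8), dilated by $c$, and integrate along the diagonal. The last term contributes zero, because $\mu_k$ is a probability measure on $\mathbb R\mathbf 1$. Hence
$$Z_u-Z_{u-1}=\sum_l\int_{\mathbb R}\int G(x\mathbf 1-cX)\,d\nu_l(X)\,dx.\tag{10}$$

Fix $l$, put $t=cR_l$, and let $x$ be at distance more than $t$ from the endpoints of $I$. The inner integral involves $G$ only on the cube of side $t$ centred at $x\mathbf 1$. In coordinate $i$, this cube meets at most two cells of the grid $\lceil t\rceil_i\mathbb Z$, and the digit at scale $\lceil t\rceil_i$ distinguishes them. On each resulting piece of the cube, $W_t$ is constant and at most $W_t^*(x)$.

So on this cube, $G(X)$ is a linear combination of functions $f(\lambda(u)X/c)$ with $f\in\mathcal F_l$, and the coefficients lie in $[0,W_t^*(x)]$. Here $\mathcal F_l$ is the list of all digit functions of the following form:

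- the $i$th factor is a tensor product of $a_i$ members of $\Psi_i$, followed by the indicator of one digit;
- $|a_i-\log_{b_i}R_l|\le1$ for each $i$;
- in coordinate $i_0$, the first member $\psi$ is replaced by $\psi-1$.

These functions are balanced, and Lemma 1 gives $\sum_{f\in\mathcal F_l}\|f\|\ll R_l^\alpha$.

Let $\Delta_l(\lambda)$ be the sum over $f\in\mathcal F_l$ of the left side of (1), with $\nu=\nu_l$. The points $x$ near the endpoints of $I$ contribute $O_R(c(N/c)^\alpha)$ to (10). Since $\Omega_u\ge c(N/c)^{1-\beta}$, we obtain
$$|Z_u-Z_{u-1}|\le\Big(\sum_lR_l^\beta\Delta_l(\lambda(u))+O_R\big((N/c)^{\alpha+\beta-1}\big)\Big)\Omega_u.$$

*Conclusion.* By (1), (9) and Lemma 2,
$$\int R_l^\beta\Delta_l\,d\rho\ll R_l^{\alpha+\beta-(1-\varepsilon)^2},$$
which tends to 0 as $R\to\infty$. Fix $R$ large. By Lemma 3(1) and Markov's inequality, $\sum_lR_l^\beta\Delta_l(\lambda(u))\le\eta/2$ for all but $\eta\log N/(2k)$ steps in base $b_{i_0}$. For all but $O_{R,\eta}(1)$ steps, we also have $1<c\le N/R$ and the $O_R$ term is at most $\eta/2$. None of these conditions involves the choice of weights. ∎

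The next lemma removes the effect of cell boundaries on $Z^*$. Put $B=\max b_i$. Given $K\ge B$, let $U_t$ be the set of points within $2Bt$ of an endpoint of $I$, or of a multiple of $\frac12\lceil Kt\rceil_i$ for some $i$. Put $Z^\circ(t)=\int_{\mathbb R\setminus U_t}W_t^*$.

**Lemma 6.** If $K$ is a sufficiently large constant, then for $1\le t_0\le N$,
$$\sup_{t_0\le t\le N}t^{-\beta}Z^*(t)\ll N^{1-\beta}+\sup_{t_0\le t\le N/K}t^{-\beta}Z^\circ(t),$$
where an empty supremum is 0.

*Proof.* Let $t\le N/K$, and cut $\mathbb R$ into intervals $J$ of length $Kt/2$. Then $|J\cap U_t|\ll t$, and $W_t^*(x)\ll K^\alpha W_{Kt}^*(x')$ for all $x,x'\in J$. Both constants are independent of $K$. Hence
$$Z^*(t)\le Z^\circ(t)+CK^{\alpha-1}Z^*(Kt).$$
Choose $K$ with $CK^{\alpha+\beta-1}\le1/2$. Then
$$t^{-\beta}Z^*(t)\le t^{-\beta}Z^\circ(t)+\tfrac12(Kt)^{-\beta}Z^*(Kt).$$
Iterate, and use $Z^*(t)\ll N$ for $N/K<t\le N$. ∎

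## 5. Proof of Theorem 3

Write $\ell_i+1=\ell_i'+\ell_i''$ with integers satisfying $|\ell_i'-\ell_i''|\le1$. Let $g_i/b_i$ be the law of the sum of two independent integers, uniform on $[0,\ell_i')$ and $[0,\ell_i'')$. Then $g_i$ has mean 1 and is supported on $[0,\ell_i)$. Its transform is a product of two factors, so Cauchy–Schwarz and Parseval give
$$\|g_i\|\le b_i/\sqrt{\ell_i'\ell_i''}<2b_i/\ell_i.$$

Apply Section 4 to the bases $b_i^L$, with $\Psi_i=\{g_i^{\otimes L},1\}$. By Lemma 1, the two norms sum to at most $\|g_i\|^L+3+L\log b_i$. So we can fix $L$ with $\alpha<\alpha_0$. Fix $\beta>0$ with $\alpha+\beta<1$, and $0<\eta_0<1$ with $(1-\eta_0)^{-2k}\le e^\beta$.

Let $\eta>0$ be small. Take $\psi_u=1$ at the exceptional steps of Proposition 5, and $\psi_u=g_{i(u)}^{\otimes L}$ at all other steps. We show by induction that
$$Z_u\ge(1-C\eta)Z_{u-1}\ge(1-\eta_0)Z_{u-1},$$
where $C$ does not depend on $\eta$.

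At an exceptional step, $Z_u=Z_{u-1}$. So let $u$ be non-exceptional. At most $k+2k\log(t/c_u)$ steps have scale in $[c_u,t)$, so the induction hypothesis gives
$$\int W_t(x\mathbf 1)\,dx\ll(t/c_u)^\beta Z_{u-1}\qquad(c_u<t\le N).$$
For $t=N$ the left side equals $N$.

If $x\notin U_t$, then $W_{Kt}$ is constant on $\{|X-x\mathbf 1|_\infty\le t\}$. Therefore $Z^\circ(t)\ll\int W_{Kt}(x\mathbf 1)\,dx$. Lemma 6 now gives $\Omega_u\le CZ_{u-1}$, with $C$ independent of $\eta$. Proposition 5 closes the induction, provided $C\eta\le\eta_0$.

The final integral is thus at least $N^{1-O(\eta)}$. Its integrand is $O(N^\alpha)$ and depends only on $\lfloor x\rfloor$. So it is positive at $\gg N^{1-\alpha-O(\eta)}$ integers. Each of these has at most $L\eta\log N$ base-$b_i$ digits that are $\ge\ell_i$. Taking $\eta$ small proves the first assertion.

For primes $p_i$, take $\ell_i=(p_i-1)/2$. Since $(4p/(p-1))^3<p$ for $p\ge67$, we have $\alpha_0<1$. By Kummer's theorem, $v_p\binom{2n}n$ is the number of carries when $n$ is added to itself in base $p$. A digit at most $(p-3)/2$ produces no carry, even if it receives one. So $v_{p_i}\binom{2n}n\le\varepsilon\log N$ for the integers found above. The largest of them has $\log n\gg\log N$, and $\varepsilon$ is arbitrary. ∎

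## 6. Proof of Theorem 2

By Kummer's theorem, we must count the integers whose digits are at most $(b-1)/2$ in both bases $b=p,q$. Use Section 4 with the single weight
$$g_b=\frac{2b}{b+1}\,1_{[0,(b+1)/2)}$$
in each base. Put
$$\delta=1-s=\sum_{b=p,q}\log_b\frac{2b}{b+1},\qquad\beta_1=\frac{\pi^2}{3\log p\log q},\qquad\beta_0=\beta_1+\sum_{b=p,q}\log_b\Big(1+\frac1b\Big).$$
We prove the theorem under the condition
$$\alpha+\beta_0<1.\tag{11}$$

**Pairs satisfying (11).** Put $a(b)=\log_b\big((1+1/b)\|g_b\|\big)$. Then (11) reads $a(p)+a(q)+\beta_1<1$. Lemma 1 gives
$$a(b)\le\log_b\sqrt{2(b+1)}<0.95\qquad(b\ge3),$$
$$a(b)\le\log_b\big((1+1/b)(2+2\log(b+1))\big).$$
The second bound tends to 0, so (11) holds once $\max(p,q)$ is large enough. It is below $0.45$ for $b\ge400$, and $\beta_1<0.1$ for $p,q\ge400$. So (11) holds for all the pairs claimed.

**A crude lower bound.** By monotonicity of the counting function, we may take $N=p^m/2$. Let $\mathcal T$ be the set of powers of $p$ or $q$ in $(1,2N)$, and put
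$$H(t)=\{x\in[0,N):\{x/T\}<1/2\text{ for all }T\in\mathcal T\text{ with }T>t\}.$$
For powers $T\ge2N$, the condition $\{x/T\}<1/2$ holds automatically on $[0,N)$. For $T\in\mathcal T$, let $T^+$ be the least power of the other prime that exceeds $T$. Put $\varphi(T)=-\log(1-T/T^+)$.

**Lemma 7.** For $1\le t\le t'$,
$$|H(t)|\ge|H(t')|\prod_{T\in\mathcal T,\ t<T\le t'}\tfrac12e^{-\varphi(T)}.$$

*Proof.* Let $T\in\mathcal T$ be a power of $b$. The set $H(T)$ is a disjoint union of intervals $J\cap J'$. Here $J$ is the first half of a period of length $bT$, and $J'$ is the first half of a period of length $T^+$. Each nonempty $J\cap J'$ either shares an endpoint with $J$ or equals $J'$.

Now impose $\{x/T\}<1/2$. The interval $J$ consists of $b$ pieces of length $T/2$, alternately kept and removed. Since $b$ is odd, both end pieces are kept. So in the first case, at least half of $J\cap J'$ is kept.

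In any interval, the removed length exceeds the kept length by at most $T/2$. So in the second case, the kept proportion is at least $\frac12(1-T/T^+)$. Multiplying over $T$ proves the lemma. ∎

Fix $\varepsilon>0$ such that $\beta=\beta_0+2\varepsilon$ satisfies $\alpha+\beta<1$. Define
$$Y(t)=\max_{T\in\mathcal T,\ T>t}\big(2\varphi(T)-\varepsilon\log(T/t)\big)_+,$$
with $Y(t)=0$ if there is no such $T$.

**Lemma 8.** We have $\sum_uY(c_u)^2\ll\log N$. Moreover, for $1\le t\le t'\le2N$,
$$|H(t')|\ll e^{Y(t)}(t'/t)^{\delta+\beta}|H(t)|.\tag{12}$$

*Proof.* Let $\omega=\log p/\log q$. Baker's theorem [Ba, Theorem 3.1] gives $C=C(p,q)$ such that $\operatorname{dist}(n\omega,\mathbb Z)\ge(2n)^{-C}$ for all $n\ge1$.

We have $\varphi(p^n)=-\log(1-q^{-\theta})$ with $\theta=\{-n\omega\}$. So $\varphi(p^n)\ge j$ forces $\theta\ll e^{-j}$. The exponents $n\ge1$ with $\varphi(p^n)\ge j$ are therefore of size $\gg e^{j/C}$ and spaced $\gg e^{j/C}$ apart. The same holds for the powers of $q$. Consequently
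$$\sum_uY(c_u)^2\ll\sum_{T\in\mathcal T}(1+\varphi(T))^3\ll\log N,$$
because each $T$ contributes to $O(1+\varphi(T))$ steps.

Now take $r$ consecutive powers of $p$, and let $L\ge1$ be an integer. The spacing bound gives
$$\sum(\varphi-L)_+\le\sum_{L\le j\le\max\varphi}\big(1+O(re^{-j/C})\big)\le\max\varphi+O(re^{-L/C}).$$
Orbits of an irrational rotation equidistribute uniformly in the starting point, and
$$\int_0^1-\log(1-q^{-\theta})\,d\theta\le\frac{\pi^2}{6\log q}.$$
Hence $\sum\min(\varphi,L)\le r\pi^2/(6\log q)+o_L(r)$.

Take $L$ large and add the corresponding bound for the powers of $q$. This gives
$$\sum_{t<T\le t'}\varphi(T)\le(\beta_1+\varepsilon)\log\frac{t'}t+2\max_{t<T\le t'}\varphi(T)+O(1)\le(\beta_1+2\varepsilon)\log\frac{t'}t+Y(t)+O(1).$$
Since $\log_p2+\log_q2+\beta_1=\delta+\beta_0$, Lemma 7 gives (12). ∎

**Comparison with the weighted integrals.** Let $u$ be a step of scale $c$. On $H(c)$, all digits at scales at least $c$ are allowed. Thus
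$$\min(Z_{u-1},Z_u)\gg(N/c)^\delta|H(c)|.\tag{13}$$

In the other direction, let $t\le N/K$, and suppose that $x\notin U_t$ and $W_t^*(x)>0$. Then $x\in I$. Let $T\in\mathcal T$ be a power of $b$ with $T>Kt$. Some point within $t$ of $x$ has allowed base-$b$ digits at all scales in $[t,T/b]$. Its residue modulo $T$ therefore lies in $[0,(T+Bt)/2]$. Since $x$ is more than $2Bt$ from every multiple of $T/2$, it follows that $\{x/T\}<1/2$. So $x\in H(Kt)$, and
$$Z^\circ(t)\ll(N/t)^\delta|H(Kt)|.\tag{14}$$

Combine (12), (13), (14), the identity $|H(2N)|=N$, and Lemma 6. With $t_0=\min(2c,N)$, we get
$$\sup_{t_0\le t\le N}(t/c)^{-\beta}Z^*(t)\ll e^{Y(c)}\min(Z_{u-1},Z_u).\tag{15}$$
Also $\max(Z_{u-1},Z_u)\ll Z^*(t_0)$. So every step satisfies
$$|\log(Z_u/Z_{u-1})|\ll1+Y(c_u).\tag{16}$$

**Conclusion.** Fix $L$ large, and then $\eta$ small in terms of $L$. By (15) and Proposition 5, every non-exceptional step with $Y(c_u)\le L$ has $|\log(Z_u/Z_{u-1})|\ll\eta e^L$.

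By Lemma 8, there are $O((\eta+L^{-2})\log N)$ other steps. For these we use (16), Lemma 8 and Cauchy–Schwarz. Altogether,
$$\sum_u|\log(Z_u/Z_{u-1})|\ll\big(\eta e^L+(\eta+L^{-2})^{1/2}\big)\log N$$
for large $N$. The factor in brackets can be made arbitrarily small, so the final integral is $N^{1+o(1)}$.

This integral is comparable to $N^\delta$ times the measure of the set of $x\in[0,N)$ for which $\lfloor x\rfloor$ has only allowed digits. That measure is $C_{p,q}(N)+O(1)$. Hence $C_{p,q}(N)=N^{1-\delta+o(1)}=N^{s+o(1)}$. ∎

## References

- [Ba] A. Baker, *Transcendental Number Theory*, Cambridge University Press, 1975.
- [BC] T. F. Bloom and E. Croot, *Integers with small digits in multiple bases*, arXiv:2509.02835.
- [BY] S. A. Burrell and H. Yu, *Digit expansions of numbers in different bases*, arXiv:1905.00832.
- [CMS] E. Croot, H. Mousavi and M. Schmidt, *On a conjecture of Graham on the p-divisibility of central binomial coefficients*, Mathematika 70 (2024).
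- [CS] E. Corso and P. Shmerkin, *Dynamical self-similarity, $L^q$-dimensions and Furstenberg slicing in $\mathbb R^d$*, arXiv:2409.04608.
- [EGRS] P. Erdős, R. L. Graham, I. Z. Ruzsa and E. G. Straus, *On the prime factors of $\binom{2n}n$*, Math. Comp. 29 (1975), 83–92.
- [Ma] J. Maynard, *Primes with restricted digits*, Invent. Math. 217 (2019).
- [Po] C. Pomerance, *Divisors of the middle binomial coefficient*, Amer. Math. Monthly 122 (2015).
- [PS] Y. Peres and W. Schlag, *Two Erdős problems on lacunary sequences: chromatic number and Diophantine approximation*, Bull. London Math. Soc. 42 (2010).
- [Sh] P. Shmerkin, *On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions*, Ann. of Math. 189 (2019).
- [Wu] M. Wu, *A proof of Furstenberg's conjecture on the intersections of ×p- and ×q-invariant sets*, Ann. of Math. 189 (2019).
- [Y1] H. Yu, *Fractal projections with an application in number theory*, arXiv:2004.05924.
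- [Y2] H. Yu, *On the absolute continuity of radial and linear projections of missing digits measures*, arXiv:2309.01298.
- [YY] A. Yavicoli and H. Yu, *Numbers omitting digits in certain base expansions*, arXiv:2503.09528.
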